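\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bt}{\mathbf t}
\newcommand{\bT}{\mathbf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tF}{\widetilde F}
\newcommand{\dbl}[1]{\left\langle\!\left\langle #1\right\rangle\!\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\age}{age}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
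\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Higher-Genus Invariants of Non-Convex Complete Intersections]{Higher-Genus Gromov--Witten Invariants of Non-Convex Complete Intersections in Weighted Projective Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Janda, Sultani and Zhou obtained genus-zero invariants of Calabi--Yau threefold complete intersections in weighted projective stacks from an extended $I$-function, with no convexity assumption. We extend their mirror theorem to all genera for hypersurfaces and in codimension two. Under the same mirror map, the potentials with twisted-sector insertions obey a BCOV Feynman rule: a graph sum with leading term the genus-$g$ potential is a rational function of degree $O(g)$. Hence all potentials lie in one finitely generated ring and converge on a common domain, and each is determined by finitely many invariants. For hypersurfaces we also prove a crepant transformation theorem in all genera.

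The main step is to realize the target as a torus-fixed component of a smooth GIT quotient on which every extension variable has positive degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth Calabi--Yau threefold complete intersection in a weighted projective stack. The bundle that cuts out $X$ is usually not convex, and then quantum Lefschetz does not apply even in genus zero. Janda, Sultani and Zhou \cite{JSZ} got around this by enlarging the GIT presentation of $X$. The quasimap $I$-function of the larger presentation has one new variable for each admissible twisted class of degree two, and its mirror map is invertible.

In higher genus, Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} predicted the form that a mirror theorem should take. The genus-$g$ potential, corrected by a sum over graphs whose propagators come from genus zero, should be a rational function of the variables of the $I$-function. For the quintic this was proved by Chang, Guo and Li \cite{CGL1,CGL2}. Their source of finiteness is a master space on which the Novikov variable has positive degree.

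For the extension variables of \cite{JSZ} the natural degree has the wrong sign. On $X_7\subset\PP(1,1,1,1,3)$, for instance, the defining equation has degree $-\frac13$ on the curve class that records a twisted insertion. In this paper we construct a master space that corrects the sign, and we deduce a mirror theorem in every genus.

\subsection{Summary and Main Results}

Let $X\subset\PP(w_0,\dots,w_n)$ be a smooth substack cut out by general polynomials $F_1,\dots,F_r$ of degrees $b_1,\dots,b_r$, where $r=n-3$ and $\sum b_j=\sum w_i$. As in \cite{JSZ}, the weights have no common factor and $X$ lies in no linear subspace, so no $b_j$ equals a $w_i$. \emph{We assume throughout that $r\le2$.} This includes all hypersurfaces and all the threefolds computed in \cite[\S6]{JSZ}.

Write the extended $I$-function of \cite{JSZ} as
\[
I(q,z)=I_0(q)\left(\one+\frac{\tau(q)}{z}+O(z^{-2})\right),\qquad q=(q_0,\dots,q_m).
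\]
Their theorem says that $I/I_0$ is the $J$-function at $\tau$, and that the resulting change of variables $q\mapsto(Q,t_1,\dots,t_m)$ is invertible. For $2g-2+k>0$, let $\mathcal F_{g,k}(q)$ be a $k$-th derivative of the genus-$g$ potential at $\tau$. The derivatives may be taken in any directions of $H^2_{\CR}(X)$, admissible or not.

In Section~\ref{sec:frames} we complete $I$ to a matrix of $I$-functions. Its Birkhoff factorization gives a propagator, and with it Feynman sums $f_{g,k}\in\CC[\![q]\!]$. For $g\ge2$,
\[
f_{g,0}=I_0^{2-2g}\mathcal F_{g,0}+(\text{contributions of stable graphs with at least one edge}).
\]

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
There are a polynomial $\Delta(q)$ with $\Delta(0)=1$ and a constant $c$, depending only on $X$, such that for all $2g-2+k>0$ the series
\[
\Delta^{2g-2+k}f_{g,k}
\]
is a polynomial in $q_0,\dots,q_m$ of degree at most $c\,(2g-2+k)$.
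\end{theorem}

\begin{corollary}\label{cor:intro}\leavevmode
\begin{enumerate}[(i)]
\item All the $\mathcal F_{g,k}$ lie in a finitely generated subring of $\CC[\![q]\!]$.
\item They converge on a common neighborhood of $q=0$, and continue meromorphically along every path that avoids $q_0\cdots q_m\Delta=0$.
\item Given the $I$-functions and $\Delta$, the series $\mathcal F_{g,k}$ is determined by the invariants of genus at most $g$ whose degree and number of markings are $O(2g-2+k)$.
\item The genus-one potential is given by the BCOV formula \eqref{eq:genus-one}, up to the integral of a rational one-form.
\end{enumerate}
\end{corollary}

A hypersurface $X$ is birational to the smooth Calabi--Yau threefolds $\tX$ that Batyrev's construction attaches to its Newton polytope. The rational functions do not change when we pass to $\tX$.

\begin{theorem}[Theorem~\ref{thm:crepant}]\label{thm:intro-crepant}
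Let $X$ be a hypersurface and let $\tX$ be any of its Batyrev models. After finitely many extension variables are added, the Feynman sums of $X$ and $\tX$ are expansions of the same rational functions, for all $g$ and $k$.
\end{theorem}

Since the Feynman rule can be inverted, this is an all-genus form of the crepant transformation conjecture \cite{CR} for these compact orbifolds.

\subsection{Higher Codimension and Initial Conditions}

Theorem~\ref{thm:intro} falls short of a complete answer in two ways. First, the genus-zero theorem of \cite{JSZ} holds in any codimension, while we use $r\le2$ in Lemma~\ref{lem:discrepancy} and Proposition~\ref{prop:master}. We do not know a master space for $r\ge3$. Second, we do not evaluate the finitely many coefficients left in each genus, the holomorphic ambiguity of \cite{BCOV}, and we do not find the best $\Delta$ and $c$.

\subsection{Related Works}

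Genus-zero mirror theorems without convexity are due to Wang \cite{Wa}, Zhou \cite{Zh} and Janda--Sultani--Zhou \cite{JSZ}. Extended presentations are developed further by Sultani and Webb \cite{SW}. Gu\'er\'e \cite{Gu} computes certain higher-genus Hodge integrals of non-convex hypersurfaces by localizing on the smooth total space of a family.

For the quintic, the finite generation predicted by Yamaguchi and Yau \cite{YY} was obtained in \cite{CGL1,GJR}, and the Feynman rule in \cite{CGL2}. Lei \cite{Le} treats the one-parameter hypersurfaces in weighted $\PP^4$ that have no orbifold points. Our graph sum is the multi-parameter orbifold version of the A-model Feynman rule of \cite{CGL2}. We also take from \cite{CGL1,CGL2} the strategy of separating the contribution of $X$ from a polynomial theory by an $R$-matrix. Fan and Lee \cite{FL} use another smooth master space with a hypersurface as a fixed component. The idea of placing a complete intersection inside a Fano variety appears for derived categories in \cite{KKLL}.

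Our localization argument is that of Coates, Givental and Tseng \cite{CGT} for toric bundles. We repeat it because our torus orbits are more complicated than theirs. Crepant transformations in all genera are known for $[\CC^3/\mu_3]$ \cite{CI,LP} and for toric Calabi--Yau $3$-orbifolds \cite{TR}. Certain quotients of Fermat hypersurfaces are treated in all genera in \cite{IMRS}. These results rely on semisimplicity, which fails for $X$.

\subsection*{Plan of the Paper}

Section~\ref{sec:prelim} defines the Feynman sums. Section~\ref{sec:master} constructs the master space, and Section~\ref{sec:loc} applies localization to it. Theorem~\ref{thm:intro} and its corollary are proved in Section~\ref{sec:mirror}, and Theorem~\ref{thm:intro-crepant} in Section~\ref{sec:crepant}. Section~\ref{sec:example} discusses $X_7$.

\subsection*{Conventions and Notation}

Pairings and correlators are normalized as in \cite{JSZ}, with complex coefficients. Koszul signs are suppressed. From now on the \emph{degree} of a class is half its Chen--Ruan degree, and $\deg z=1$. We write $H$ for the hyperplane class, $w$ for the least common multiple of the weights, and $\langle x\rangle$ for the fractional part of $x$.

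The twisted sectors $X_\alpha$ are connected curves of age $1$, or finite sets of points of age $1$ or $2$ \cite[\S2.2]{JSZ}. By the Lefschetz theorem, the even cohomology has a basis consisting of the classes $H^j\one_\alpha$ for connected $X_\alpha$ and the classes $\one_o$ of the points $o$ of disconnected $X_\alpha$. The letter $\phi$ runs over this basis. All odd classes have degree $\frac32$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ancestors and Graph Sums}

Consider the Gromov--Witten theory of a smooth Deligne--Mumford stack, possibly equivariant or twisted. Let $\bH$ be its state space, $\eta=\sum\gamma_i\otimes\gamma^i$ the inverse of the pairing, and $\fm$ the maximal ideal of the complete coefficient ring. For an even $\tau\in\fm\bH$, let $\dbl{\cdots}_g$ denote correlators summed over curve classes and over additional insertions of $\tau$. Set
\[
L(z)a=a+\sum_i\gamma^i\dbl{\frac{\gamma_i}{-z-\psi},a}_0 .
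\]
Then $L(z)\one$ is the $J$-function at $-z$. We use the following standard facts \cite{Gi,CG,Ts}. The operator $L$ is symplectic, that is, $(L(-z)a,L(z)b)=(a,b)$, and
\begin{equation}\label{eq:two-point}
\sum_{i,j}\gamma^i\otimes\gamma^j\dbl{\frac{\gamma_i}{-z-\psi},\frac{\gamma_j}{-z'-\psi}}_0=\frac{\eta-(L(z)\otimes L(z'))\eta}{z+z'} .
\end{equation}
For a divisor class $D$ put $\partial_Dq^\beta=(\beta\cdot D)q^\beta$. Then
\begin{equation}\label{eq:qde}
(D-z\partial_D)\circ L=L\circ\nabla_D,\qquad\text{where }\nabla_D=C_D-z\partial_D,\quad C_D=(D+\partial_D\tau)\star .
\end{equation}

Inserting $a(z)$ as an \emph{ancestor} means replacing $z$ by the cotangent class pulled back from $\Mbar_{g,k}$. Suppose that the $\psi$-classes are nilpotent. For $\bt\in\fm\bH[\![z]\!]$ there is a unique $\sigma\in\fm\bH$ such that, with $L$ taken at $\sigma$, the series $\bT=z+[L^{-1}(\bt-z)]_+$ is divisible by $z$. Correlators with additional insertions of $\bt(\psi)$ have two properties.
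\begin{enumerate}
\item[(A1)] For $a\in\bH[\![z]\!]$, the series $a(z)+\sum_i\gamma^i\dbl{\frac{\gamma_i}{-z-\psi},a(\psi)}_0$ lies in $L\,\bH[\![z]\!]$.
\item[(A2)] For $2g-2+k>0$, descendants $a_1,\dots,a_k$ may be replaced by the ancestors $[L^{-1}a_i]_+$ at $\sigma$, if the insertions of $\bt$ are replaced by ancestor insertions of $\bT$. This holds for classes on $\Mbar_{g,k}$.
\end{enumerate}

Suppose we are given vertex correlators on $\bH[\![z]\!]$, a symmetric \emph{propagator} $P(z,z')\in\bH^{\otimes2}[\![z,z']\!]$, and \emph{legs} $a_1,\dots,a_k$. Their \emph{graph sum} is the sum, over connected stable graphs of type $(g,k)$ weighted by $1/|\Aut|$, of the contraction of these tensors. Graph sums compose. If the vertex correlators are themselves graph sums with propagator $B$ and with legs transformed by an operator $A(z)$, then the result is a single graph sum with legs $Aa_i$ and propagator
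\begin{equation}\label{eq:compose}
B+(A(z)\otimes A(z'))P .
\end{equation}
To see this, expand each edge into the two terms and contract the edges that carry $B$.

\subsection{Extended GIT Presentations}

We need a wider class of extensions than \cite{JSZ}. Introduce variables $p_1,\dots,p_r$, and let $\cA\subset\ZZ^{n+1+r}$ be the set of exponents of the monomials of $\sum p_jF_j(x)$.

\begin{definition}
An \emph{extension vector} is an element $\nu\in\ZZ^{n+1+r}+\QQ\cdot(\vec w,-\vec b)$ such that $\min_i\nu(x_i)=0$ and $\nu\cdot\mu\ge0$ for all $\mu\in\cA$. The sum of its entries is an integer $a(\nu)$. We call $\nu$ \emph{crepant} if $a(\nu)=1$.
\end{definition}

Given a list $\nu_1,\dots,\nu_l$, add variables $y_1,\dots,y_l$ and multiply the monomial with exponent $\mu$ by $\prod y_a^{\nu_a\cdot\mu}$. This gives a polynomial $\Phi=\sum p_j\tF_j(x,y)$. Let $G$ be the torus whose character lattice is generated by the following characters of $x_i$, $y_a$ and $\tF_j$:
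\[
\chi_{x_i}=(w_i;-\nu_1(x_i),\dots,-\nu_l(x_i)),\qquad\chi_{y_a}=(0;0,\dots,1,\dots,0),\qquad\xi_j=(b_j;\nu_1(p_j),\dots,\nu_l(p_j)).
\]
Let $W=\{\tF_1=\dots=\tF_r=0\}$. For a character with positive entries, the semistable points are those with $x\ne0$ and all $y_a\ne0$, and the quotient of $W$ is $X$.

We write curve classes as $\beta=(d_0/w;d_1,\dots,d_l)$ and put $q^\beta=\prod q_a^{d_a}$. The $I$-function $\sum q^\beta I_\beta$ is defined as in \cite[\S2.4]{JSZ}. It is a power series in $q_0,\dots,q_l$, and $I_\beta$ is homogeneous of degree
\begin{equation}\label{eq:degree}
-\beta\cdot c_1(W)=\sum_ad_a(a(\nu_a)-1),\qquad\text{where }c_1(W)=\sum\chi-\sum\xi_j .
\end{equation}
On a quasimap with $d_a=0$ the section $y_a$ has no zeros. So setting $q_a=0$ amounts to deleting $\nu_a$ from the list.

Each twisted sector gives an extension vector $\nu_\alpha=(\langle\alpha w_i\rangle,-\langle\alpha b_j\rangle)$, and $a(\nu_\alpha)$ is the age of $X_\alpha$. The presentation of \cite[\S3.2]{JSZ} is the one given by the crepant vectors $(\langle\alpha w_i\rangle+\delta_\Lambda(i),\,-\langle\alpha b_j\rangle-\delta_\Gamma(j))$, in the notation used there.

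\subsection{Frames and Feynman Sums}\label{sec:frames}

Let $\Gamma$ be a smooth $G$-variety with a proper equivariant map to $W$. Evaluation at $0$ maps the stacky loop space to $[W/G]$, which we regard as a derived zero locus. The relative tangent complex at a quasimap $f$ is the cohomology of $f^*\mathbb T_{[W/G]}(-0)$. It lies in degrees $0$ and $1$, because $f$ sends the generic point into $X$. So the fiber product of the loop space with $[\Gamma/G]$ has a perfect obstruction theory. Using it in place of the loop space in the definition of $I$ gives a series $I_\Gamma$. This is a version for cycles of the insertions in \cite{CK2}. The degrees \eqref{eq:degree} increase by the virtual codimension of $\Gamma$.

Fix a list $\cE$ of crepant vectors. For Theorem~\ref{thm:intro} it is the list of \cite{JSZ}. Adjoin all the $\nu_\alpha$, with variables $y_\alpha$ and $q_\alpha$. For a rational character $D$ put $\cD_D=D+z\partial_D$, and identify $H$ with $(1;0,\dots,0)$. Define
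\[
I_{H^j}=\cD_H^jI,\qquad I_{H^j\one_\alpha}=q_\alpha^{-1}\cD_H^j\cD_{\chi_{y_\alpha}}I,\qquad I_{\one_o}=q_\alpha^{-1}I_{\Gamma_o}.
\]
Here $\Gamma_o$ is obtained as follows. Take the points of $W$ with $y_\alpha=0$ and all other $y_a=1$ whose coordinates $x_i$ with $\alpha w_i\in\ZZ$ represent $o$. Then $\Gamma_o$ is an equivariant resolution of the closure of their $G$-orbits. The first two kinds of series are derivatives of the hypergeometric series $I$. The third occurs only for disconnected sectors.

\begin{lemma}\label{lem:frame}
Each $I_\phi$ is a power series with constant term $\phi$. Its $q^\beta$-coefficient has degree $\deg\phi+\sum d_a(a(\nu_a)-1)$.
\end{lemma}

\begin{proof}
The operator $\cD_{\chi_{y_\alpha}}$ multiplies the $q^\beta$-term by $d_\alpha z$, and $y_\alpha$ vanishes on $\Gamma_o$. So only terms with $d_\alpha\ge1$ are divided by $q_\alpha$. For the class with $q^\beta=q_\alpha$, the degrees $\beta\cdot\chi_{x_i}$ and $\beta\cdot\xi_j$ lie in $(-1,0]$. The quasimaps with no base point at $\infty$ are unobstructed and form $X_\alpha\times\mathbb A^1$, where the second factor records the zero of $y_\alpha$. They contribute $\one_\alpha/z$ to $I$.

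At the point of $W$ given by $o$ and $y_\alpha=0$, the $x$-derivatives of $\tF$ equal those of $F$ at $o$. Hence $W$ is smooth there, and $\Gamma_o$ is locally the divisor $y_\alpha=0$. The fiber product is therefore $\{o\}\times\{0\}$, which contributes $\one_o$. The degrees follow from \eqref{eq:degree}.
\end{proof}

Now set the variables outside $\cE$ to zero. Each $I_\phi$ becomes homogeneous of degree $\deg\phi$, and $I$ defines $I_0$ and $\tau$ as in the introduction. The matrix with columns $I_\phi(-z)$ is the identity at $q=0$. So it factors uniquely as
\begin{equation}\label{eq:birkhoff}
\big(I_\phi(-z)\big)_\phi=\big(1+O(z^{-1})\big)\,e(z),
\end{equation}
with $e(z)$ polynomial in $z$. We call the columns $e_\phi(z)$ the \emph{frame}. Note that $e_\one=I_0\one$. Define the dual frame by $(e^\phi(-z),e_{\phi'}(z))=\delta_{\phi\phi'}$, and put
\begin{equation}\label{eq:propagator}
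P(z,z')=\frac{\eta^{\mathrm{ev}}-\frac12\sum_\phi\big(e_\phi(z)\otimes e^\phi(z')+e^\phi(z)\otimes e_\phi(z')\big)}{z+z'} .
\end{equation}
Here $\eta^{\mathrm{ev}}$ is the part of $\eta$ in even cohomology. The numerator vanishes at $z'=-z$, so $P$ is a polynomial, homogeneous of degree $2$.

\begin{definition}
A \emph{Feynman sum} $f_{g,k}$ is a graph sum with propagator \eqref{eq:propagator} and with legs chosen among $ze_\one$ and the $e_\phi$ of degree $1$. A vertex of type $(g',k')$ carries $I_0^{2-2g'-k'}$ times the ancestor correlator of $X$ at $\tau$.
\end{definition}

\section{A Fano Master Space}\label{sec:master}

We will add variables to $W$ until its first Chern class becomes a stability condition for $X$. The danger is that singular points of $W$ become stable. We first enlarge the presentation so that this can be avoided.

\subsection{Destabilizing the Singular Points}

For $v\in\ZZ_{\ge0}^{n+1}$, let $v(F_j)$ be the least $v$-weight of a monomial of $F_j$.

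\begin{lemma}\label{lem:discrepancy}
If $v\ne0$ and some entry of $v$ is zero, then $\sum v_i>\sum v(F_j)$.
\end{lemma}

\begin{proof}
The difference is the log discrepancy of the monomial valuation $v$ for the pair $(\CC^{n+1},\sum\{F_j=0\})$. Its center is a nonzero proper coordinate subspace $V$.

Suppose that $V$ meets the cone over $X$ away from the origin. The pair has normal crossings there. So the log discrepancy is positive unless $V$ is locally an intersection of some of the divisors. In that case $V$ would contain the cone over $X$, which is excluded.

Suppose that $V$ meets the cone only at the origin. If no $F_j$ vanishes on $V$, then all $v(F_j)=0$. Otherwise $r=2$, and after renumbering $V$ is the $x_n$-axis, $F_1|_V=0$, and $F_2$ contains a power of $x_n$. Then $v(F_2)=0$ and $b_2>w_n$. Assume that $v(F_1)\ge\sum v_i$, and let $o\in\PP(\vec w)$ be the point given by $V$. The singular locus of $X_1=\{F_1=0\}$ misses the ample divisor $\{F_2=0\}$, so it is finite. Take a general hypersurface $S$ of sufficiently divisible degree through $o$, and put
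\[
B=(1-\epsilon)X_1+\delta S+\{x_n=0\},\qquad0<\epsilon\ll\delta\ll1 .
\]
Then $-(K_{\PP(\vec w)}+B)$ is ample. The non-klt locus of $B$ contains $\{x_n=0\}$ and has $o$ as an isolated point. This contradicts the Koll\'ar--Shokurov theorem that the non-klt locus of a pair with $-(K+B)$ ample is connected \cite[Theorem~5.48]{KM}.
\end{proof}

By a \emph{critical point} we mean a critical point $(x,y,p)$ of $\Phi$ with $p\ne0$.

\begin{proposition}\label{prop:pure}
Any finite list of extension vectors can be enlarged, by vectors with $a(\nu)\ge1$, so that some rational character $\theta_0$ with positive entries has the following property. For each critical point there is a $\beta$ such that
\begin{equation}\label{eq:destabilize}
\beta\cdot\chi\ge0\text{ for the nonzero coordinates among }x,y,\qquad\beta\cdot\theta_0<0,\qquad\beta\cdot\xi_j<0\text{ if }p_j\ne0 .
\end{equation}
\end{proposition}

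\begin{proof}
Write $\theta_0=(1;\epsilon_1,\dots,\epsilon_l)$. On the hyperplane $\{\mu\cdot(\vec w,-\vec b)=1\}\subset\RR^{n+1+r}$, attach an affine function to each variable:
\[
\ell_{x_i}=\mu(x_i),\qquad\ell_{p_j}=\mu(p_j),\qquad\ell_{y_a}=\nu_a\cdot\mu+\epsilon_a .
\]
At $\mu\in\cA$, their linear parts are the exponents of the corresponding monomial of $\Phi$. Let $\mathsf P$ be the polyhedron on which all these functions are nonnegative, and put $|\mu|=\sum_j\mu(p_j)$. The \emph{face} of a point $(x,y,p)$ is the subset of $\mathsf P$ on which the functions of its vanishing coordinates are zero. We will make the faces of all critical points empty.

\emph{Step 1: a sequence of blow-ups.} Start with the empty list. Let $Y_0$ be the toric stack with homogeneous coordinates $x\ne0$ and $p\ne0$, a $\PP^{r-1}$-bundle over $\PP(\vec w)$. Since $X$ is smooth, so is $\{\Phi=0\}\subset Y_0$. Hence the ideal generated by the monomials of $\Phi$ has order at most one everywhere. Functorial order reduction \cite[Theorem~3.68]{Ko} gives blow-ups $Y_N\to\dots\to Y_0$ after which the weak transform of this ideal is trivial. Each center lies in the zero locus of the current weak transform. By functoriality the centers are torus invariant, so we may assume that each is a toric stratum.

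We add one variable for each blow-up. At stage $i$ we choose $R_i>0$ such that
\begin{enumerate}[(a)]
\item the slice $\mathsf P\cap\{|\mu|=R_i\}$ is the polytope of an ample class on $Y_i$;
\item the face of each critical point is disjoint from $\{|\mu|\le R_i\}$.
\end{enumerate}
For $i=0$ take $R_0=1$. Critical points then have $x=0$, and their faces are empty.

Suppose that the next center is the vanishing locus of a set $S$ of variables. Add a variable $y$ with
\[
\ell_y=\sum_{s\in S}\ell_s-|\mu|+R_i .
\]
Every monomial of $\Phi$ vanishes on the center, so the linear part $\nu$ of $\ell_y$ is nonnegative on $\cA$. The new polynomial $\Phi'$ is obtained by multiplying the variables in $S$ by $y$ and then dividing by $y$. Put $R_{i+1}=R_i+\delta$ with $\delta>0$ small. On the new slice, $\ell_y\ge0$ truncates the face corresponding to $S$. This gives (a).

A critical point of $\Phi'$ with $y\ne0$ gives a critical point of $\Phi$ with the same vanishing coordinates. So it satisfies (b) for small $\delta$. Now consider a point with $y=0$ whose face meets $\{|\mu|\le R_i+\delta\}$. On that face $\sum_S\ell_s=|\mu|-R_i$. Let $\mathbf x$ be the point obtained by setting the variables in $S$ to zero. If $\delta$ is small, compactness shows that the old face of $\mathbf x$ meets $\{|\mu|=R_i\}$. So $p\ne0$ at $\mathbf x$, and $d\Phi(\mathbf x)\ne0$ by (b). Since $\Phi$ vanishes on the center, $\partial_s\Phi(\mathbf x)\ne0$ for some $s\in S$. This number is the value of $\partial_s\Phi'$ at the given point, which is therefore not critical. There are finitely many vanishing patterns, so one $\delta$ works for all of them. This proves (b).

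The vector $v=(\nu(x_i))$ records the orders of the $x_i$ along the new divisor. That divisor maps to a nonempty proper stratum of $\PP(\vec w)$, so Lemma~\ref{lem:discrepancy} applies to $v$. Since $\nu(p_j)\ge-v(F_j)$, the vector $\nu$ is an extension vector with $a(\nu)\ge1$.

\emph{Step 2: the last stage.} At each torus-fixed point of $Y_N$, some monomial $\mu\in\cA$ does not vanish. Translating the corresponding vertex of the slice by $t\mu$, with $t\ge0$, does not change which functions $\ell$ vanish on it. Hence all slices with $|\mu|\ge R_N$ have the same normal fan, and the recession cone of $\mathsf P$ is generated by $\cA$. In particular every nonempty face meets $\{|\mu|\le R_N\}$. By (b), the faces of critical points are empty.

Now adjoin the given extension vectors. They are nonnegative on the recession cone, so for large $\epsilon_a$ their functions are positive on $\mathsf P$. The polyhedron does not change, and critical points still have empty faces.

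\emph{Step 3: separation.} Fix a critical point. Suppose that a convex combination $c\,\theta_0+\sum_{p_j\ne0}c_j\xi_j$ equals a nonnegative combination of the characters of its nonzero coordinates $x,y$. Let $\mu$ be the vector formed by the coefficients of the $\chi_{x_i}$ and by the $c_j$. If $c>0$, then $\mu/c$ lies in the face of the point, which is empty. If $c=0$, then $\mu$ is a nonzero element of the recession cone, and the linear parts of the functions of the vanishing coordinates are zero on it. Some element of $\cA$ then has the same property. So a monomial of $\Phi$ is nonzero at a singular point of $\{\Phi=0\}$. This contradicts Bertini's theorem, because the coefficients are general.

Thus a compact convex set is disjoint from a closed convex cone. A separating linear function is the required $\beta$.
\end{proof}

\subsection{Construction of the Master Space}

Apply Proposition~\ref{prop:pure} to the list consisting of $\cE$, the $\nu_\alpha$ and, if $r=2$, the two unit vectors at $p_1$ and $p_2$. From now on $W$ and $G$ refer to the resulting list. All its vectors have $a(\nu)\ge1$.

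\begin{proposition}\label{prop:master}
There are a representation $U$ of $G\times T$, where $T=\CC^*$ acts with nonzero weights, and $T$-invariant quadratic forms $Q_j$ on $U$ of character $\xi_j$, with the following properties. Put
\[
W_M=\{\tF_j+Q_j=0\text{ for all }j\}\subset\CC^{n+1+l}\times U,\qquad\theta=c_1(W_M)=c_1(W)+\det U .
\]
\begin{enumerate}[(i)]
\item $W_M$ is an irreducible complete intersection. Its $\theta$-semistable points are stable and smooth. Let $M$ be the quotient stack.
\item $T$ acts with positive weights on the nonconstant $G$-invariant monomials. In particular $M^T$ is proper.
\item The locus where the coordinates of $U$ vanish is $X$. It is a connected component of $M^T$ with normal bundle $U$. A general rational character of $G$ has nonzero $T$-weight on every other component.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose one $\beta$ as in \eqref{eq:destabilize} for each vanishing pattern of critical points. Let $\Theta$ be the open convex cone of characters on which all these $\beta$ are negative. It contains $\theta_0$.

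For a character $a$ and an integer $K\ge3$, define a \emph{block} of variables $v_0,\dots,v_K,u_1,\dots,u_K$ with characters and quadratic forms
\[
\chi_{v_i}=a-(K-i)\xi_1-i\xi_2,\qquad\chi_{u_i}=\xi_1-\chi_{v_i},\qquad Q_1=\sum_{i=1}^Ku_iv_i,\qquad Q_2=\sum_{i=1}^Ku_iv_{i-1}.
\]
If $r=1$, put $\xi_2=\xi_1$ and $p_2=0$, and omit $Q_2$. The characters of a block add up to $a$.

Choose a rational basis of characters $a_0,\dots,a_l\in\Theta$ with positive entries. Choose $K$ so large that $\beta\cdot(a_s-K\xi_j)>0$ for all $s$ whenever $\beta\cdot\xi_j<0$. Let $U$ consist of $n_s$ blocks with parameter $a_s$ for each $s$, and add up their quadratic forms. Then $\theta=c_1(W)+\sum n_sa_s$. The set of characters that occur does not depend on the $n_s$. So for large general $n_s$, the character $\theta$ has positive entries, lies in $\Theta$, and lies in no proper subspace spanned by characters of variables. Hence semistable points are stable.

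Consider a point of $W_M$ at which $\sum p_j\,d(\tF_j+Q_j)=0$ for some $p\ne0$. In each block, with $u_0=u_{K+1}=0$, we get
\[
p_1u_i+p_2u_{i+1}=0\quad(0\le i\le K),\qquad p_1v_i+p_2v_{i-1}=0\quad(1\le i\le K).
\]
The first equations force $u=0$. Then $\tF=0$, so $(x,y,p)$ is a critical point. If $p_2=0$, only $v_0$ can be nonzero. If $p_1=0$, only $v_K$ can be nonzero. In all cases the chosen $\beta$ is nonnegative on the characters of the nonzero coordinates, while $\beta\cdot\theta<0$. So the point is unstable. The locus $u\ne0$ in $W_M$ is an affine bundle over the $(x,y,u)$-space, and $u=0$ has codimension at least $3$ in the ambient space. This proves (i).

For (ii), choose a cocharacter $\varphi$ that is positive on all $\chi_{x_i}$ and $\chi_{y_a}$, with $\varphi\cdot\xi_1=\varphi\cdot\xi_2=2b$ for a positive integer $b$. To find it, start from $(1;\epsilon,\dots,\epsilon)$ with $\epsilon$ small. If $r=2$, increase the entry belonging to the unit vector at $p_1$ or $p_2$. Then rescale. Within a block, $\varphi\cdot\chi_{v_i}$ does not depend on $i$. Give $v_i$ the $T$-weight $b-\varphi\cdot\chi_{v_i}$, which is nonzero for large $K$, and give $u_i$ the opposite weight. The product of the actions of $T$ and $\varphi$ has positive weight on every variable, and (ii) follows.

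At a $T$-fixed point of $M$, the action of $T$ is undone by a rational cocharacter of $G$. This cocharacter is zero exactly when $u=v=0$. Together with $dQ_j(0)=0$, this gives (iii).
\end{proof}

\section{Localization}\label{sec:loc}

Give $q^\beta$ the degree $\beta\cdot\theta$. It is positive for nonzero effective quasimap classes of $M$, and for $q_0,\dots,q_l$. Let $\Lambda$ be the completed algebra generated by these monomials. Their exponents may be negative, or fractional with bounded denominators. By a \emph{polynomial} we mean in this section a finite sum of such Laurent monomials.

We define the $T$-equivariant invariants of $M$ by localization, and set the equivariant parameter to $1$. Let $Z=M^T$, with its theory twisted by the inverse Euler class of the normal bundle. Restriction identifies the state spaces of $M$ and $Z$, together with their pairings. We denote both by $\bH$.

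\subsection{Polynomiality}

Zhou's theorem \cite[Theorem~1.12.2]{Zh} states that $J^\infty(\bt+\mu(q,-z))=J^{0^+}(\bt)$, where $\mu=[zI-z]_+$. It applies to GIT quotients of affine local complete intersections whose semistable points are stable and smooth. Its proof is equivariant for any torus that commutes with $G$.

\begin{lemma}\label{lem:polynomial}\leavevmode
\begin{enumerate}[(i)]
\item There is a polynomial $\tau_M\in\fm\bH$ such that $I^M(-z)=L^M(z)\one$, with $L^M$ taken at $\tau_M$.
\item In a fixed basis, the ancestor correlators of $M$ of type $(g,k)$ at $\tau_M$ are polynomials of degree $O(2g-2+k)$.
\item For $\Gamma\to W\subset W_M$ as in Section~\ref{sec:frames}, $(L^M)^{-1}I^M_\Gamma(-z)$ is a polynomial in $q$ and $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep the equivariant parameter during this proof. The series $I^M$, expanded at $z=\infty$, has coefficients in non-localized equivariant cohomology. It is homogeneous of degree $0$ because $\theta=c_1(W_M)$. So $\mu$ has degree $1$. As nonconstant monomials have positive degree, $\mu$ is a polynomial and does not involve $z$. This gives (i), with $\tau_M=\mu$.

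Embed the affine quotient equivariantly in some $\mathbb A^N$. The spaces of stable maps are proper over $\mathbb A^N$, and equivariant pushforwards to $\mathbb A^N$ vanish in dimensions greater than $N$. So a monomial can occur in a correlator with non-localized insertions $\gamma_iz^{j_i}$ only if its degree is at most
\[
N+(\dim M-3)(g-1)+\sum(\deg\gamma_i+j_i-1).
\]
Since $\sum j_i\le3g-3+k$, this proves (ii).

For (iii), take the $0^+$-graph space with one marking, required to lie over $\infty$. It allows no rational tails over $0$, so evaluation at $0$ is defined and we can form the fiber product with $[\Gamma/G]$. The evaluation map at the marking is proper. So the equivariant pushforward of the virtual class is polynomial in $z$. It has degree $\operatorname{codim}\Gamma-\beta\cdot\theta$, and hence vanishes for all but finitely many $\beta$.

Now localize with respect to the rotation of the domain, as in \cite[\S5]{CK1} and \cite[\S4]{CCK}. A fixed quasimap consists of a fixed point of the loop space and a two-pointed chain over $\infty$. The condition $\Gamma$ concerns only the first part. So the sum of the pushforwards, at $-z$, is the two-point operator of the $0^+$-theory applied to $I^M_\Gamma(-z)$. Differentiating Zhou's formula at $\bt=0$ identifies this operator with $(L^M)^{-1}$.
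\end{proof}

\subsection{The Graph Sum}

The coefficients of $L^M$ are rational functions of $z$. We expand them at $z=0$.

\begin{proposition}\label{prop:graph}
There is a $\sigma\in\fm\bH$ such that, with $L^Z$ taken at $\sigma$, the operator $A=(L^Z)^{-1}L^M$ has no negative powers of $z$. The ancestor correlators of $M$ are graph sums with legs transformed by $A$ and with propagator
\[
B=\frac{\eta-(A(z)\otimes A(z'))\eta}{z+z'} .
\]
The vertices carry the ancestor correlators of $Z$ at $\sigma$, with additional insertions of $\bT=z-zA(z)\one$.
\end{proposition}

\begin{proof}
A finite cover of $T$ acts on the domain of a fixed stable map. Call a component \emph{moving} if the action on it is nontrivial. A moving component is rational with at most two special points. The other components map to $Z$. At a marking on a moving component, $\psi$ has nonzero weight and $1/(-z-\psi)$ is a power series in $z$. At any other marking, $\psi$ is nilpotent and only negative powers of $z$ occur. So $[\cdot]_+$ selects the fixed loci on which the marking lies on a moving component.

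Call a maximal connected union of non-moving components a \emph{vertex} if it is not contracted by the stabilization to $\Mbar_{g,k}$. All moving components are contracted. So the rest of the curve consists of rational trees of three kinds: tails containing none of the $k$ markings, tails containing exactly one, and bridges containing none. A tree meets a vertex at a node whose other branch is moving. The smoothing of this node has nonzero weight. Hence the decomposition is constant on each component of the fixed locus. By the splitting axiom, the localization contribution \cite{GP} factors, with $\eta/(-\psi-\psi')$ at each such node. Nodes inside a tree may deform, but we do not need to describe them.

By the first paragraph, tails of the first kind and insertions of $\tau_M$ on the vertex add up to the descendant insertion $\bt=z-[zL^M\one]_+$. A marking with insertion $a$, on the vertex or on a tail, gives $[L^Ma]_+$. The bridges give the part of \eqref{eq:two-point} for $M$ that is nonnegative in both $z$ and $z'$.

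Let $\sigma$ be the point determined by $\bt$. The negative part of $L^Ma$ comes from fixed loci whose first marking lies on a non-moving component. Decomposing these in the same way identifies $L^Ma$ with the series in (A1) for $Z$, with input $[L^Ma]_+$. Hence $A$ has no negative powers.

Now apply (A2) at each vertex. Put $S=(L^Z)^{-1}$. It has no positive powers of $z$, so $[S[\,\cdot\,]_+]_+=[S\,\cdot\,]_+$. The legs therefore become $Aa$, and $\bT=z-zA\one$. Applying $S(z)\otimes S(z')$ to \eqref{eq:two-point} gives
\[
\frac{(S(z)\otimes S(z'))\eta-\eta}{z+z'}+B .
\]
Since $S$ and $A$ are symplectic, the first term has only negative powers and $B$ is a power series. So the propagator is $B$.
\end{proof}

\subsection{Restriction to $X$}\label{sec:restriction}

Let $\pi$ be the projection of $\bH$ to the summand belonging to $X$. The \emph{order} of a series in $z$ with values in this summand is the least degree of its terms. Here the variables $q$ are not counted.

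Let $u$ now run over all coordinates of $U$, with $T$-weights $\lambda_u$, and put $\kappa=\prod\lambda_u$. Fix logarithms of the $\lambda_u$. By Riemann--Roch, the twisting class on stable maps to $X$ is
\[
\prod_u\lambda_u^{\,g-1-\beta\cdot\chi_u+\sum_i\age_i(\chi_u)}\cdot(1+\text{classes of positive degree}).
\]
We absorb these constants by rescaling $q^\beta$ by $\prod\lambda_u^{-\beta\cdot\chi_u}$ and each sector by $\prod\lambda_u^{-\age(\chi_u)}$. The dimension axiom for a Calabi--Yau threefold then gives the following.
\begin{enumerate}
\item[$(*)$] A twisted correlator of $X$ with insertions of degrees $o_i$ vanishes if $\sum(o_i-1)>0$. If $\sum(o_i-1)=0$, it is $\kappa^{g-1}$ times the untwisted correlator.
\end{enumerate}
Similarly, the twisted $\eta$ has order at least $3$, with leading part $\kappa$ times the untwisted one.

\begin{lemma}\label{lem:leading}
The class $\pi\sigma$ has no component in degree $0$. There are polynomial vectors $P_\phi\in\bH[z]$, with $P_\one=\one$, such that $e^\tw_\phi=\pi AP_\phi$ has coefficients in $\Lambda$ and order at least $\deg\phi$. Let $\cE'$ be the list of all crepant vectors of the presentation. The degree-one part of $\pi\sigma$ is the mirror map $\tau$ of $\cE'$, and the part of $e^\tw_\phi$ of degree $\deg\phi$ is the frame $e_\phi$ of $\cE'$.
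\end{lemma}

\begin{proof}
Define $I^M_\phi$ by the formulas of Section~\ref{sec:frames}, applied to $M$. By Lemma~\ref{lem:polynomial} and \eqref{eq:qde}, $I^M_\phi(-z)=L^MP_\phi$ with $P_\phi$ polynomial.

A $T$-fixed quasimap that sends $\infty$ into $X$ has $u=0$. So by localization, $\pi I^M$ is obtained from the $I$-function of $W$ by multiplying the term of class $\beta$ by
\[
\prod_u\frac{\prod_{j\le0}(\lambda_u+\chi_u+jz)}{\prod_{j\le\beta\cdot\chi_u}(\lambda_u+\chi_u+jz)}=\prod_u\lambda_u^{-\lceil\beta\cdot\chi_u\rceil}\cdot(1+\text{terms of positive order}),
\]
where $j\equiv\beta\cdot\chi_u$ modulo $\ZZ$. The constant is exactly the rescaling above. For $I_\Gamma$, the condition $u(0)=0$ adds the factor $\prod(\lambda_u+\chi_u+(\beta\cdot\chi_u)z)$, with leading part $\kappa$. Multiply $P_\phi$ by a suitable constant. Since every $a(\nu)\ge1$, Lemma~\ref{lem:frame} shows that $\pi I^M_\phi$ is a power series in $q_0,\dots,q_l$ of order at least $\deg\phi$. Its leading part is the series $I_\phi$ of $\cE'$.

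Write $\pi\sigma=\sigma_0\one+\sigma'$ with $\sigma'$ of positive degree. On the summand of $X$ we have $L^Z=e^{-\sigma_0/z}L'$, where $L'$ is taken at $\sigma'$. By $(*)$, $L'$ does not lower the order, and its leading part is the untwisted operator at the degree-one part of $\sigma'$. We have
\[
\pi I^M_\phi(-z)=e^{-\sigma_0/z}L'e^\tw_\phi .
\]
Take $\phi=\one$ and compare the coefficients of $\one$. This expresses $e^{-\sigma_0/z}$ as a quotient of two invertible power series in $z$, so $\sigma_0=0$. The bound on the order follows. The leading part of the displayed equation is a factorization of the form \eqref{eq:birkhoff}, and its uniqueness gives the last assertion.
\end{proof}

\section{Mirror Theorem}\label{sec:mirror}

\subsection{Rationality}\label{sec:rationality}

\begin{theorem}\label{thm:main}
For every finite list $\cE$ of crepant vectors there are a polynomial $\Delta(q)$ with $\Delta(0)=1$ and a constant $c$ with the following properties.
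\begin{enumerate}[(i)]
\item The pairings $(e_\phi(-z),e_{\phi'}(z))$ and the matrices $\Omega_D=e^{-1}\nabla_De$ have coefficients in $\CC[q,\Delta^{-1}]$.
\item For $2g-2+k>0$, every $\Delta^{2g-2+k}f_{g,k}$ is a polynomial of degree at most $c\,(2g-2+k)$.
\end{enumerate}
\end{theorem}

We first set up the degree count. For a Laurent polynomial $\Delta$ that is a unit of $\Lambda$, let $\cO$ be the ring of Laurent polynomials with $\Delta$ inverted. Fix $c_0\ge1$ that bounds the exponents of $\Delta$. An element of $\cO$ has \emph{size} at most $s$ if it is $\Delta^{-s}$ times a Laurent polynomial with exponents bounded by $c_0s$. Size is subadditive under products, does not grow under sums, and grows by at most $1$ under $\partial_D$.

Call a series in $z$, or in $z$ and $z'$, \emph{tame} if its coefficients of degree $j$ lie in $\cO$ and have size $O(j+1)$. Tameness is preserved by products, by exact division by $z+z'$, and by inverting a matrix whose constant term is invertible over $\cO$.

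\begin{lemma}\label{lem:projector}
For a suitable $\Delta$, the projector $\Pi(z)=A^{-1}\pi A$ is tame.
\end{lemma}

\begin{proof}
Take a general $D$ as in Proposition~\ref{prop:master}(iii), and let $C$ be the operator $C_D$ of $M$. Its entries are polynomials by Lemma~\ref{lem:polynomial}. By \eqref{eq:qde}, $A$ intertwines the connections of $M$ and $Z$. Hence $C$ is conjugate by $A(0)$ to the operator $C_D$ of $Z$, and
\[
[C,\Pi]=z\partial_D\Pi .
\]
On the summand of $X$, the operator $C_D$ raises degrees by $(*)$ and Lemma~\ref{lem:leading}, so it is nilpotent. On the other summands it is invertible modulo $\fm$. So the characteristic polynomial of $C$ is $x^\rho h(x)$, where $\rho=\operatorname{rank}\pi$ and $\Delta=h(0)$ is a unit of $\Lambda$.

Write $\Pi=\sum\Pi_jz^j$. Then $\Pi_0$ is the spectral projector onto the generalized kernel of $C$, and it is defined over $\cO$. For $j>0$,
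\begin{equation}\label{eq:recursion}
[C,\Pi_j]=\partial_D\Pi_{j-1},\qquad\Pi_j-\Pi_0\Pi_j-\Pi_j\Pi_0=\sum_{0<i<j}\Pi_i\Pi_{j-i}.
\end{equation}
Decompose matrices into blocks using $\Pi_0$. The second equation determines the diagonal blocks of $\Pi_j$. The first determines the other two, since $\operatorname{ad}C$ is invertible over $\cO$ on them. By induction, $\Pi_j$ has size at most $c_1(2j-1)$ for a constant $c_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: a rational graph sum.} We have $e^\tw_\phi=A\Pi P_\phi$, and $A$ is symplectic. So the Gram matrix of the $e^\tw_\phi$ is tame. By Lemma~\ref{lem:leading}, these vectors form a basis over $\Lambda[\![z]\!]$ of the even part of the summand of $X$. Enlarge $\Delta$ so that the constant term of the Gram matrix is invertible over $\cO$. The dual basis is then also $A$ applied to tame vectors. The dual of $e^\tw_\phi$ has order at least $3-\deg\phi$, with leading part $\kappa e^\phi$. The connection matrices in this basis are tame, since they can be computed on $M$.

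Let $N^{\mathrm{ev}}(z,z')$ be the symmetrized sum of the $e^\tw_\phi$ tensored with their duals, as in \eqref{eq:propagator}. Let $\pi'$ be the projection to the odd cohomology of $X$, and put $\pi''=1-\pi$. Define
\[
N=N^{\mathrm{ev}}+(\pi'\otimes\pi'+\pi''\otimes\pi'')(A\otimes A)\eta .
\]
Since $A$ preserves parity, Lemma~\ref{lem:projector} gives $N=(A\otimes A)N_M$ with $N_M$ tame. Both $N$ and $N_M$ equal $\eta$ at $z'=-z$.

For $k\ge1$, form the graph sum $\mathcal G$ with the ancestors of $M$ at the vertices, with propagator $(\eta-N_M)/(z+z')$, and with legs among $z\Pi\one$ and the $\Pi P_\phi$ with $\deg\phi=1$. A stable graph has $O(2g-2+k)$ vertices and edges, and the total power of $z$ that contributes is at most $3g-3+k$. By Lemma~\ref{lem:polynomial}, $\mathcal G$ lies in $\cO$ and has size $O(2g-2+k)$.

\emph{Step 2: its value.} By \eqref{eq:compose} and Proposition~\ref{prop:graph}, $\mathcal G$ is the graph sum for $Z$ with propagator $(\eta-N)/(z+z')$ and legs $ze^\tw_\one$ or $e^\tw_\phi$. This propagator does not connect $X$ to the other components of $Z$. The graphs are connected and have a leg, so all vertices lie over $X$.

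The legs and the insertions $\pi\sigma$ and $\pi\bT$ have order at least $1$. The even part of the propagator has order at least $2$, and the odd part has order at least $3$. By $(*)$, only the parts of orders $1$ and $2$, respectively, contribute. The leading part of $\pi\bT$ is $z(1-I_0)\one$. By the dilaton equation, it multiplies a vertex of type $(g',k')$ by $I_0^{2-2g'-k'}$. Each edge gives a factor $\kappa$, and each vertex gives $\kappa^{g'-1}$. Therefore
\begin{equation}\label{eq:value}
\mathcal G=\kappa^{g-1}f_{g,k},
\end{equation}
where $f_{g,k}$ is the Feynman sum of $\cE'$ in the rescaled variables. By the dilaton equation again, $f_{g,1}$ with leg $ze_\one$ equals $(2g-2)f_{g,0}$, which covers $k=0$. The pairings and connection matrices of $\cE'$ are the leading parts of those in Step~1, up to the constant $\kappa$. So their coefficients lie in $\cO$.

\emph{Step 3: removing variables.} Let $f$ be one of these power series. Replace $\Delta$ by its norm to remove fractional exponents, and clear negative exponents. We get an identity $\Delta^sf=R$, where $\Delta$ and $R$ are ordinary polynomials, and $s$ and $\deg R$ are $O(2g-2+k)$. Order lexicographically the monomials in the variables outside $\cE$, and let $\Delta_0$ be the coefficient of the lowest one in $\Delta$. Setting those variables to zero turns $f$ into the corresponding series $f_0$ for $\cE$. Comparing lowest terms shows that $\Delta_0^sf_0$ is a coefficient of $R$.

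An irreducible factor of $\Delta_0$ that vanishes at the origin divides this coefficient in $\CC[\![q]\!]$. By faithful flatness it divides it in $\CC[q]$, so all such factors can be cancelled. A suitable power of what remains of $\Delta_0$, normalized at the origin, is the required $\Delta$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
Let $\chi$ be the Euler characteristic of $H^*_{\CR}(X)$. The insertions of a nonzero vertex have average degree $1$. The string and dilaton equations therefore reduce a vertex of type $(g',k')$ to a linear combination of series $\mathcal F_{g',k''}$ with $k''\le k'$, pairings, and $\dbl{z\one}_1=\chi/24$. Hence
\[
f_{g,k}=I_0^{2-2g-k}\dbl{e_{\phi_1}(0),\dots,e_{\phi_k}(0)}_g+(\text{terms involving only }\mathcal F_{g',k'}\text{ with }3g'+k'<3g+k).
\]
By induction, every $\mathcal F_{g,k}$ lies in the algebra generated over $\CC[q,\Delta^{-1}]$ by the coefficients of $e(z)$ and $e(z)^{-1}$. This proves (i). The polynomial in Theorem~\ref{thm:main}(ii) is determined by the Taylor expansion of $f_{g,k}$ to order $c\,(2g-2+k)$. So the same induction proves (iii).

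Let $\mathbb I$ be the matrix \eqref{eq:birkhoff} at $z=1$. Its first factor is $L$, by the proof of Lemma~\ref{lem:leading}. So \eqref{eq:qde} gives $(D-\partial_D)\mathbb I=\mathbb I\,\Omega_D$. This system has logarithmic poles along the coordinate hyperplanes, and its other poles lie on $\Delta=0$. Hence the formal solution $\mathbb I$ converges and continues analytically. By homogeneity, \eqref{eq:birkhoff} is a factorization into block triangular matrices. So the entries of $e$ are rational functions of those of $\mathbb I$, regular at the identity. This proves (ii).

For (iv), write $e=e^0+ze^1+\cdots$ and $E=e^1(e^0)^{-1}$. Let $\delta_j$ be the determinant of $e^0$ on classes of degree $j$, and let $\equiv$ denote equality modulo rational functions. The bivector $P(0,0)$ is the symmetrization of $-(E\otimes1)\eta^{\mathrm{ev}}$. The vector $\nabla_De_\one=I_0(D+\partial_D\tau)-z(\partial_DI_0)\one$ is a rational combination of the allowed legs. So the rationality of $f_{1,1}$ gives
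\[
\dbl{D+\partial_D\tau}_1\equiv\frac{\chi}{24}\partial_D\log I_0+\frac12\tr(C_DE).
\]
The $z$-linear part of $\nabla_De=e\,\Omega_D$ reads $[C_D,E]=(\partial_De^0)(e^0)^{-1}+e^0\Omega_D^1(e^0)^{-1}$. Multiply by the degree operator and take the trace. Since $C_D$ raises degrees by one, we get $\tr(C_DE)\equiv\sum_jj\,\partial_D\log\delta_j$. Now $\delta_0=I_0$, and $\delta_0\delta_3$ and $\delta_1\delta_2$ are rational by Theorem~\ref{thm:main}(i). So the genus-one potential $\mathcal F_1$ satisfies
\begin{equation}\label{eq:genus-one}
d\mathcal F_1=\Big(\frac\chi{24}-\frac32\Big)d\log I_0-\frac12\,d\log\delta_1+(\text{a rational one-form}).\qedhere
\end{equation}
\end{proof}

\section{Crepant Transformations}\label{sec:crepant}

\subsection{Batyrev Models}

Let $r=1$. Let $\square$ be the Newton polytope of $F_1$, translated by $-(1,\dots,1)$. It is reflexive \cite{Sk}, and its polar $\square^\circ$ is a lattice polytope for $\ZZ^5/\ZZ\vec w$. Choose a projective simplicial fan that refines the face fan of $\square^\circ$ and has all boundary lattice points as rays. A general anticanonical hypersurface $\tX$ in this toric variety is a smooth Calabi--Yau threefold that avoids the singular points \cite{Ba}. We call it a \emph{Batyrev model} of $X$.

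A boundary lattice point of $\square^\circ$ has a unique representative $v\in\ZZ^5+\QQ\vec w$ with $\min v_i=0$. The extension vector $(v,-v(F_1))$ is crepant. Add these vectors to the list of \cite{JSZ}, enlarge the list as in Section~\ref{sec:master}, and let $\cE'$ consist of all its crepant vectors.

The polytope of the character $\xi_1$ is now a translate of $\square$. Choose one variable for each ray of the fan, and perturb their inequalities by a small ample class. Relax the other inequalities slightly, so that they become redundant. This gives characters $\widetilde\theta$, arbitrarily close to $\xi_1$, for which the quotient of $W$ is $\tX$. The non-crepant variables do not vanish on the $\widetilde\theta$-stable locus, so their exponents $d_a$ are still nonnegative.

Define $I_\phi$ for $\tX$ by the formulas of Section~\ref{sec:frames}, with stability $\widetilde\theta$, and set the non-crepant variables to zero. Put $e_\phi=L^{-1}I_\phi(-z)$, with $L$ taken at the mirror map of $\tX$.

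\begin{theorem}\label{thm:crepant}
These $e_\phi$ are polynomial in $z$, and form a basis of the even cohomology of $\tX$ after passing to the fraction field of the coefficient ring. The resulting pairings, connection matrices and Feynman sums of $\tX$ are expansions of the rational functions that Theorem~\ref{thm:main} gives for $X$ and $\cE'$.
\end{theorem}

\subsection{A Master Space with Two Ends}

We need one asymptotic formula. For $\lambda\ne0$ put
\[
g_\lambda(x)=\sum_{j\ge0}\frac{(q')^j}{j!\,z^j\prod_{i=1}^j(\lambda+x+iz)},
\]
and let $h\in q'\CC[\![q']\!]$ solve $h(h+\lambda)=q'$. Write $\vartheta=q'\partial/\partial q'$, and give $x$ degree $1$.

\begin{lemma}\label{lem:riccati}
With $\sigma_0\in q'\CC[\![q']\!]$ defined by $\vartheta\sigma_0=h$, we have
\[
g_\lambda(x)=e^{\sigma_0/z}\,(1+h/\lambda)^{-x/z}\,(1+2h/\lambda)^{-1/2}\,(1+\text{terms of positive order}).
\]
\end{lemma}

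\begin{proof}
We have $z\vartheta(z\vartheta+\lambda+x)g_\lambda=q'g_\lambda$. So $\mathbf h=z\vartheta\log g_\lambda$ satisfies $z\vartheta\mathbf h+\mathbf h(\mathbf h+\lambda+x)=q'$. Solving recursively in $q'$ shows that $\mathbf h\in q'\CC[\![q',x,z]\!]$. To first order in $x$ and $z$, it equals $h-(xh+z\vartheta h)/(\lambda+2h)$. Now integrate, using $\vartheta h=h(h+\lambda)/(\lambda+2h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crepant}]
\emph{Step 1: the master space.} The cone $\Theta$ in the proof of Proposition~\ref{prop:master} contains $\theta_0$ and $\xi_1$. So we may assume that it contains $\widetilde\theta$. Choose the $a_s\in\Theta$ so that they span a cone around $\theta_0+\widetilde\theta$, and construct $U$, $W_M$ and $\theta$ as before. For suitable large $n_s$, there is a general character $\zeta$ such that $\theta+\zeta$ and $\theta-\zeta$ lie in $\Theta$ and in the chambers of $X$ and $\tX$, respectively.

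Replace $G$ by $G\times\CC^*$. Add variables $s_+$ and $s_-$ with characters $(0,1)$ and $(\zeta,1)$, and with $T$-weights $0$ and $1$. Let $M$ be the quotient of $W_M\times\CC^2$ at its first Chern class $(\theta+\zeta,2)$. A semistable point projects to a point of $W_M$ that is semistable for a character between $\theta-\zeta$ and $\theta+\zeta$. This segment lies in $\Theta$, so $M$ is smooth. Part (ii) of Proposition~\ref{prop:master} holds after adding to $\varphi$ a large cocharacter of the new factor.

The loci $\{u=s_-=0\}$ and $\{u=s_+=0\}$ are fixed components, equal to $X$ and $\tX$. A general character of $G$ has nonzero weight on all other fixed components. Lemma~\ref{lem:polynomial} and Proposition~\ref{prop:graph} hold for $M$, with $\Gamma\times\CC^2$ in place of $\Gamma$. We define the $P_\phi$ as before, except that we omit the division by $q_\alpha$ on all three spaces. This only multiplies the quantities to be compared by the same monomials.

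\emph{Step 2: the two ends.} Let $q'$ be the Novikov variable of the new factor. Along $X$, the variable $s_-$ is one more normal direction, with character $\zeta$ and weight $1$. Summing over the degree of $s_+$ multiplies the term of class $\beta$ in Lemma~\ref{lem:leading} by $g_1(\zeta+(\beta\cdot\zeta)z)$. Let $h_+$ be the root of $h(h+1)=q'$ that vanishes at $q'=0$.

Insert Lemma~\ref{lem:riccati} into the proof of Lemma~\ref{lem:leading}. The first factor shows that $\sigma$ has component $\sigma_0\one$ along $X$, which does not affect ancestor correlators. By the divisor equation, the second factor rescales the variables $q$. The third multiplies $I_0$ and the frame by a common scalar. So \eqref{eq:value} becomes
\begin{equation}\label{eq:two-ends}
\mathcal G_+=\big(\kappa(1+2h_+)\big)^{g-1}f^X_{g,k}(q_+),\qquad q_+^\beta=q^\beta(1+h_+)^{-\beta\cdot\zeta}\prod_u\lambda_u^{-\beta\cdot\chi_u}.
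\end{equation}
Here $\mathcal G_+$ is the graph sum on $M$ formed with the projector $\Pi_+$ of $X$.

Along $\tX$ the same computation applies with character $-\zeta$, weight $-1$ and monomials $q^\beta(q')^{-\beta\cdot\zeta}$. The root in Lemma~\ref{lem:riccati} is then $1+h_-$, where $h_-=-1-h_+$ is the other root of $h(h+1)=q'$. The scalar is $-1+2(1+h_-)=1+2h_-$. The rescaling is $(h_-/q')^{\beta\cdot\zeta}=(1+h_-)^{-\beta\cdot\zeta}$. So we obtain the same scalar and the same substitution, with $h_-$ in place of $h_+$. Call this substitution $q_-$.

\emph{Step 3: conjugation.} Let $D$ be the sum of a general character of $G$ and $(0,1)$. The operator $C_D$ has the single eigenvalue $h_+$ on the summand of $X$, and $h_-$ on that of $\tX$. Its other eigenvalues differ from these modulo $\fm$. Let $\mathbb K$ be the fraction field of the ring of Laurent polynomials. By \eqref{eq:recursion}, the projectors $\Pi_\pm$ of $X$ and $\tX$ have coefficients in $\mathbb K(h_+)$. The Galois involution exchanges $h_+$ and $h_-$ and commutes with $\partial_D$. So it exchanges $\Pi_+$ and $\Pi_-$. It fixes the $P_\phi$ and the correlators of $M$.

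In particular, the even cohomologies of $X$ and $\tX$ have the same dimension, and the Gram matrices of the vectors $\Pi_\pm P_\phi$ are conjugate. The coefficient of $z^{\deg\phi+\deg\phi'-3}$ in such a matrix gives the pairing of the leading parts, divided by $\kappa(1+2h_\pm)$. These coefficients form an invertible matrix for $X$, hence also for $\tX$. So the $e_\phi$ of $\tX$ form a basis. They are polynomial in $z$ because they are leading parts of power series.

Step~2 of the proof of Theorem~\ref{thm:main} therefore applies to $\tX$. It gives
\[
\mathcal G_-=\big(\kappa(1+2h_-)\big)^{g-1}f^{\tX}_{g,k}(q_-).
\]
The involution sends $\mathcal G_+$ to $\mathcal G_-$. Extend it to an automorphism of an algebraic closure, and apply it to \eqref{eq:two-ends}, where $f^X_{g,k}$ is a rational function. Only integral classes $\beta$ occur for the variety $\tX$, so the choice of roots does not matter. We get $f^{\tX}_{g,k}(q_-)=f^X_{g,k}(q_-)$, and the substitution $q\mapsto q_-$ is injective. The same argument applies to the pairings and the connection matrices, and the dilaton equation covers $k=0$.
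\end{proof}

\section{Example}\label{sec:example}

\subsection{$X_7$ in $\PP(1,1,1,1,3)$}

The presentation in \cite[\S6.1]{JSZ} uses the single vector $\nu_{1/3}$. Its equation is
\[
y^2A_7+yx_4A_4+x_4^2A_1=0,
\]
where $A_j$ has degree $j$ in $x_0,\dots,x_3$. The characters of $x_0,\dots,x_3$ are $(1;-\frac13)$, that of $x_4$ is $(3;0)$, and that of the equation is $\xi=(7;-\frac13)$. Adding only a nondegenerate quadratic form to the equation would make the first Chern class a positive multiple of $\xi$. Then $q_1$ would have negative degree. The unpaired variables $v_0$ of Proposition~\ref{prop:master} move the first Chern class into the positive quadrant.

The singular locus of the cone is $\{y=x_4=0\}\cup\{x=0\}$. On these two pieces \eqref{eq:destabilize} holds with $\beta=(-1;-3)$ and $\beta=(-1;0)$. All sectors are connected, so the whole frame comes from derivatives of a hypergeometric series.

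Here $\chi=-240$, and $\delta_1$ is $I_0^2$ times the Jacobian of the mirror map. So \eqref{eq:genus-one} says that
\[
d\left(\mathcal F_1+\frac{25}2\log I_0+\frac12\log\det\frac{\partial(\log Q,t)}{\partial(\log q_0,q_1)}\right)
\]
is a rational one-form. The chamber containing $\xi$ gives the crepant resolution of the $\frac13(1,1,1)$ point, which is a hypersurface in a $\PP^1$-bundle over $\PP^3$. For this pair, Theorem~\ref{thm:crepant} is a compact counterpart of the correspondence between $[\CC^3/\mu_3]$ and local $\PP^2$.

\end{document}
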